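\documentclass{article}
\usepackage[left=3.2cm,right=3.2cm]{geometry}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Mesoscopic fluctuations for unitary invariant ensembles:\\ optimal test functions and Lipschitz potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove the mesoscopic central limit theorem for the Hermitian matrix model $e^{-N\operatorname{Tr}V(H)}$ at all scales $1/N\ll\eta\ll1$. If $V$ is real-analytic, it holds for every test function whose limiting variance is finite. This answers a question of Lambert, and the statement fails for some $C^\infty$ potentials. If $V$ is only locally Lipschitz, it holds at almost every point of the equilibrium measure for test functions in $H^s$, $s>1/2$. The main tool applies to all orthogonal polynomial ensembles: the local sine-kernel limit, with no rate of convergence, implies the mesoscopic CLT at almost every point. In particular, the CLT holds almost everywhere on the absolutely continuous part of an arbitrary compactly supported measure.
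\end{abstract}

\tableofcontents

\section{Introduction and results}

Let $\nu_N$ be a measure on $\R$ with finite moments and infinite support. The associated orthogonal polynomial ensemble of size $N$ is the law on $\R^N$ proportional to
\[
\prod_{i<j}(\lambda_i-\lambda_j)^2\,d\nu_N(\lambda_1)\cdots d\nu_N(\lambda_N).
\]
It is determinantal, and its kernel $K_N$ projects $L^2(\nu_N)$ onto the space $\Pol_N$ of polynomials of degree less than $N$. When $d\nu_N=e^{-NV(x)}dx$ and
\begin{equation}\label{growth}
\lim_{|x|\to\infty}\frac{V(x)}{\log(1+x^2)}=+\infty,
\end{equation}
the $\lambda_k$ are the eigenvalues of a Hermitian matrix with density proportional to $e^{-N\operatorname{Tr}V(H)}$.

We call a sequence $\eta_N>0$ a \textbf{mesoscopic scale} if $\eta_N\to0$ and $N\eta_N\to\infty$. For a real test function $f$, we set
\[
\Xi_Nf=\sum_{k=1}^Nf(\lambda_k),\qquad \Xi_N^{x_0,\eta}f=\sum_{k=1}^Nf\Big(\frac{\lambda_k-x_0}{\eta_N}\Big),\qquad
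\sigma(f)^2=\frac1{4\pi^2}\iint_{\R^2}\Big|\frac{f(x)-f(y)}{x-y}\Big|^2dxdy .
\]
Thus $\sigma$ is the homogeneous $H^{1/2}$ seminorm. Our subject is the central limit theorem
\begin{equation}\label{clt}
\Xi_N^{x_0,\eta}f-\E\big[\Xi_N^{x_0,\eta}f\big]\ \Rightarrow\ \mathcal N\big(0,\sigma(f)^2\big).
\end{equation}
If $V$ is locally Lipschitz, its equilibrium measure $\mu_V$ has a density $\varrho_V$ (see section~\ref{s:context}). The bulk $J_V$ is the set of points at which $\varrho_V$ is continuous and positive.

\begin{theorem}\label{thm:main}
Let $V:\R\to\R$ be locally Lipschitz and satisfy \eqref{growth}, let $d\nu_N=e^{-NV}dx$, and let $\eta_N$ be any mesoscopic scale.
\begin{itemize}
\item[(i)] If $V$ is real-analytic and $x_0\in J_V$, then \eqref{clt} holds for every $f$ with $\sigma(f)<\infty$. Moreover, there is a constant $C_V$ such that, for all such $f$ and all $N\ge C_V$,
\begin{equation}\label{global}
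\Var[\Xi_Nf]\le C_V\,\sigma(f)^2 .
\end{equation}
\item[(ii)] If $x_0\in J_V$, then \eqref{clt} holds for every compactly supported $f$ with $\sigma(f)<\infty$.
\item[(iii)] There is a set of full $\mu_V$-measure, which contains $J_V$ and depends only on $V$, at every point $x_0$ of which \eqref{clt} holds for all $f\in H^s(\R)$, $s>1/2$.
\end{itemize}
\end{theorem}
\proof Section~\ref{s:UIE}.\qed\\

In part (i), the only condition on $f$ is that the right-hand side of \eqref{clt} be defined. The support of $\mu_V$ may have several components and $V$ may be critical. The next result shows that analyticity cannot be replaced by smoothness in (i), and hence that compact support cannot be dropped in (ii).

\begin{proposition}\label{thm:counter}
There exist $V\in C^\infty(\R)$ satisfying \eqref{growth} with $0\in J_V$, a mesoscopic scale $\eta_N$, and $f\in L^1(\R)$ with $\sigma(f)<\infty$, such that $\Xi_N^{0,\eta}f-\E[\Xi_N^{0,\eta}f]$ is not tight.
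\end{proposition}
\proof Appendix~\ref{s:counter}.\qed\\

Soshnikov \cite{Sos} proved the analogue of \eqref{clt} for the classical compact groups. Lambert \cite{Lam} proved \eqref{clt} for real-analytic $V$, $\eta_N=N^{-\alpha}$ and $f\in C^1$ with compact support, using the Riemann--Hilbert asymptotics of \cite{DKMVZ}. In the one-cut case he extended it to bounded, compactly supported $f\in H^{1/2}$. He asked whether $f\in H^{1/2}\cap L^1(\R)$ suffices, noting that this was open even for the GUE. Theorem~\ref{thm:main}(i) gives a positive answer for all the potentials that he considered.

Later work treats $\beta$-ensembles for all $\beta>0$, with smooth potentials and test functions. Bekerman and Lodhia \cite{BL} assume that $V\in C^6$ is one-cut and off-critical. Peilen \cite{Pei} reaches all mesoscopic scales for non-critical multi-cut potentials and compactly supported $f\in C^{13}$. See also \cite{BMP,DLP} for analytic potentials. Test functions of low regularity have mostly been studied at the global scale. Kopel \cite{Kop} obtained a sharp condition for the GUE, and the class $H^{1/2+\epsilon}$ was reached in \cite{LS} for smooth Wigner matrices in the bulk and in \cite{Zha} for Gaussian $\beta$-ensembles; see also \cite{SW}.

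For a fixed measure $\nu$, Breuer and Duits \cite{BD} proved \eqref{clt} for $\eta_N=N^{-\alpha}$ and compactly supported $f\in C^1$, provided that the recurrence coefficients converge at a rate $n^{-\beta}$ with $\beta>\alpha$. Their method was developed further in \cite{BO,Ofn,Liu}.\\

The proof of theorem~\ref{thm:main} rests on a result that needs no assumption on $\nu_N$. Let $\C_+$ be the upper half-plane and $g_z(x)=1/(x-z)$. For a complex random variable, $\Var X$ means $\E|X-\E X|^2$. We will see that the formula
\begin{equation}\label{r}
\Var[\Xi_Ng_z]=\frac{1-r_N(z)^2}{4(\Im z)^2},\qquad z\in\C_+,
\end{equation}
defines a function $r_N$ with values in $[0,1)$. We call it the \textbf{reflection coefficient}. We say that the \textbf{sine-kernel limit} holds at $x_0$ if there are positive numbers $\epsilon_N=O(1/N)$ such that, under the change of variables $x=x_0+\epsilon_N\xi$, $x'=x_0+\epsilon_N\xi'$,
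\begin{equation}\label{sine}
K_N(x,x')^2\,d\nu_N(x)d\nu_N(x')\longrightarrow\Big(\frac{\sin\pi(\xi-\xi')}{\pi(\xi-\xi')}\Big)^2d\xi d\xi'\qquad\text{vaguely.}
\end{equation}

\begin{theorem}\label{thm:general}
Let $(\nu_N)$ be any sequence of measures with finite moments and infinite support.
\begin{itemize}
\item[(i)] Given $x_0$ and $\eta_N>0$, the CLT \eqref{clt} holds for all $f\in\bigcup_{s>1/2}H^s(\R)$ if and only if $r_N(x_0+\eta_N\zeta)\to0$ for every $\zeta\in\C_+$.
\item[(ii)] At Lebesgue-almost every point $x_0$ where the sine-kernel limit holds, \eqref{clt} holds for all mesoscopic scales and all $f\in H^s(\R)$, $s>1/2$.
\end{itemize}
\end{theorem}
\proof Section~\ref{s:general}.\qed\\

The corresponding theorem of \cite{Lam} requires uniform asymptotics for the kernel on the whole mesoscopic window, with a polynomial error. Here only the microscopic limit is used. This limit is known in great generality, for instance by \cite{LL} for varying weights and by \cite{ELS} for fixed measures. The latter gives the following.

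\begin{corollary}\label{thm:fixed}
Let $\nu_N=\nu$ be any compactly supported probability measure, and let $w$ be the density of its absolutely continuous part. For almost every $x_0$ with $w(x_0)>0$, the CLT \eqref{clt} holds for all mesoscopic scales and all $f\in H^s(\R)$, $s>1/2$.
\end{corollary}
\proof Section~\ref{s:propagation}.\qed\\

Breuer and Duits \cite{BD} asked whether the rate condition on the recurrence coefficients could be weakened, and whether the support could have several components. The corollary answers both questions at almost every point. Our methods are specific to $\beta=2$, and we do not treat windows centred at an edge or at a zero of $\varrho_V$.\\

Section~\ref{s:general} contains the proofs of theorem~\ref{thm:general} and corollary~\ref{thm:fixed}. The key point is that $r_N$ obeys a mean value inequality, so that its smallness propagates from the microscopic scale to all larger ones. In section~\ref{s:UIE}, we bound $r_N$ at the microscopic scale for Lipschitz potentials, and then prove two variance estimates in terms of $\sigma(f)$. The counterexample is constructed in the appendix.

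\section{Proof of theorem~\ref{thm:general}}\label{s:general}

We write $P_z(x)=\Im z/(\pi|x-z|^2)$ for the Poisson kernel, and $d$ for the hyperbolic distance on $\C_+$ given by $|dz|/\Im z$. Harnack's inequality reads $P_z\le e^{d(z,w)}P_w$. The letters $C,c$ denote positive constants that do not depend on $N$, and we often drop the index $N$.

\subsection{The reflection coefficient}

Let $p_k$ be the orthonormal polynomials of $\nu$, and let $\Pi$ be the orthogonal projection onto $\Pol_N$. We recall the Christoffel--Darboux formula, in which $a>0$ is the ratio of the leading coefficients of $p_{N-1}$ and $p_N$, and the variance formula:
\begin{gather}
(x-y)K(x,y)=a\big(p_N(x)p_{N-1}(y)-p_{N-1}(x)p_N(y)\big),\label{CD}\\
\Var[\Xi_Nf]=\frac12\iint|f(x)-f(y)|^2K(x,y)^2d\nu(x)d\nu(y)=\|(1-\Pi)f\Pi\|_{HS}^2 .\label{var}
\end{gather}
For $z\notin\R$ and $\tau\in\C_+$, define
\[
q_k(z)=\int\frac{p_k(x)}{z-x}d\nu(x),\quad m_-=\frac{p_N}{p_{N-1}},\quad m_+=-\frac{q_N}{q_{N-1}},\quad e_\tau(x)=\frac{a\,|p_N(x)+\tau p_{N-1}(x)|^2}{\Im\tau}.
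\]
The function $q_{N-1}$ does not vanish, because $p_{N-1}(z)q_{N-1}(z)=\int p_{N-1}(x)^2(z-x)^{-1}d\nu(x)$ is not real. For real $x$ and $y$, formula \eqref{CD} and Harnack's inequality give, respectively,
\begin{equation}\label{e}
(x-y)^2K(x,y)^2\le e_\tau(x)e_\tau(y),\qquad e_\tau(x)\le e^{d(\tau,\tau')}e_{\tau'}(x).
\end{equation}

Up to normalization, $m_\pm$ are the Weyl functions of the two halves of the Jacobi matrix cut at site $N$. Comparing such functions in the hyperbolic metric is a technique of Breimesser--Pearson \cite{BP} and Remling \cite{Rem}. Exact formulae for correlations of resolvents, of the kind used below, appear in \cite{BE}.

\begin{lemma}\label{l:r}
The functions $m_\pm$ map $\C_+$ into $\C_+$. For $z\in\C_+$,
\begin{equation}\label{mass}
\int P_z\,e_{m_+(z)}\,d\nu=\frac1\pi,
\end{equation}
and \eqref{r} holds with
\[
r(z)=\frac{|m_-(z)+\overline{m_+(z)}|}{|m_-(z)+m_+(z)|}=\tanh\tfrac12d\big(m_-(z),-\overline{m_+(z)}\big).
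\]
Moreover, if $E_z=p_N+m_+(z)p_{N-1}$, then $\Var[\Xi_Ng_z]=\mathcal K(z)\mathcal D(z)$, where
\begin{equation}\label{KD}
\mathcal K(z)=\max_{p\in\Pol_N}\frac{|p(z)|^2}{\|p\|_{L^2(\nu)}^2},\qquad \mathcal D(z)=\frac{\pi}{\Im z}\,\frac{\int P_z|E_z|^2d\nu}{|E_z(z)|^2}.
\end{equation}
\end{lemma}

\proof Let $y=\Im z$. By \eqref{CD}, $\mathcal K(z)=K(z,\bar z)=a|p_{N-1}(z)|^2\Im m_-(z)/y$, so $\Im m_-(z)>0$.

By the definition of $m_+$, we have $\int E_zg_z\,d\nu=0$. Also, $E_z$ is orthogonal to the polynomials of degree at most $N-2$. Writing $pg_z=p(z)g_z+(p-p(z))g_z$, we see that $E_zg_z\perp\Pol_N$. Hence
\[
\int|E_z|^2g_z\,d\nu=\int\frac{p_N(x)-p_N(z)}{x-z}E_z(x)\,d\nu(x)=\frac{m_+(z)}a .
\]
Taking imaginary parts gives $\Im m_+(z)>0$ and \eqref{mass}.

Next, $E_z(z)=p_{N-1}(z)(m_-+m_+)(z)\neq0$ and $E_zg_z/E_z(z)-g_z\in\Pol_N$. Thus $(1-\Pi)g_z=E_zg_z/E_z(z)$, and the squared norm of this function is $\mathcal D(z)$. For $p\in\Pol_N$ we have $(1-\Pi)g_zp=p(z)(1-\Pi)g_z$. So \eqref{var} yields
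\[
\Var[\Xi_Ng_z]=\mathcal K(z)\mathcal D(z)=\frac{\Im m_-(z)\,\Im m_+(z)}{y^2|m_-(z)+m_+(z)|^2},
\]
which is \eqref{r}.\qed\\

By the Schwarz--Pick lemma applied to $m_\pm$,
\begin{equation}\label{lip}
|r(z)-r(z')|\le d(z,z').
\end{equation}

\subsection{A variance estimate for all ensembles}

For $k\ge0$, let $\mathcal J_k$ be the family of intervals $[j2^{-k},(j+2)2^{-k}]$, $j\in\mathbb Z$. If $2^{-k-1}<|x-y|\le2^{-k}$, then $x$ and $y$ lie in a common $J\in\mathcal J_k$, and $|x-y|\ge|J|/4$.

\begin{lemma}\label{l:Hs}
For each $s>1/2$ there is $C_s$ such that $\Var[\Xi_N^{x_0,\eta}f]\le C_s\|f\|_{H^s}^2$ for all $\nu$, $N$, $x_0$, $\eta$ and all (continuous) $f\in H^s(\R)$.
\end{lemma}

\proof An affine image of an orthogonal polynomial ensemble is again one, so we may take $x_0=0$ and $\eta=1$. We may also take $s<1$. Let $J$ be an interval with centre $x_J$, and let $z=x_J+i|J|$. If $x\in J$ and $|x-y|\ge|J|/4$, then $|g_z(x)-g_z(y)|\ge c/|J|$. By \eqref{r} and \eqref{var}, the set of such pairs has mass at most $C$ for the measure $K^2\,d\nu\,d\nu$. Sorting the pairs in \eqref{var} by the size of $|x-y|$, we get
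\[
\Var[\Xi_Nf]\le C\sum_{k\ge0}\sum_{J\in\mathcal J_k}(\osc_Jf)^2+C\sum_{J\in\mathcal J_0}\sup_Jf^2 .
\]
The Sobolev embedding gives
\[
(\osc_Jf)^2\le C_s|J|^{2s-1}\iint_{J^2}\frac{|f(x)-f(y)|^2}{|x-y|^{1+2s}}dxdy
\]
and $\sup_Jf^2\le2(\osc_Jf)^2+\int_Jf^2$ for $J\in\mathcal J_0$. Summing these bounds proves the lemma.\qed\\

We will use the following approximation principle several times. Suppose that \eqref{clt} holds for functions $f_j$, that $\sigma(f-f_j)\to0$, and that
\begin{equation}\label{approx}
\lim_{j\to\infty}\limsup_{N\to\infty}\Var\big[\Xi_N^{x_0,\eta}(f-f_j)\big]=0 .
\end{equation}
Then \eqref{clt} holds for $f$. Indeed, $|\E e^{itX}-\E e^{itY}|\le|t|\Var[X-Y]^{1/2}$ for centred $X$ and $Y$.

\subsection{Gaussian fluctuations}

We now prove theorem~\ref{thm:general}(i). As in \cite{BD}, we treat resolvents first and conclude by density. After an affine change of variables, we may assume that $x_0=0$ and $\eta_N=1$. By residues, the bilinear form associated with $\sigma^2$ satisfies
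\begin{equation}\label{cov}
\sigma(g_w,g_{w'})=\begin{cases}-(w-w')^{-2}&\text{if }\Im w\,\Im w'<0,\\0&\text{if }\Im w\,\Im w'>0.\end{cases}
\end{equation}
If \eqref{clt} holds for $\Re g_z$ and $\Im g_z$, then Fatou's lemma gives $\liminf\Var[\Xi_Ng_z]\ge1/(4(\Im z)^2)$. Hence $r_N(z)\to0$.

Conversely, suppose that $r_N\to0$ on $\C_+$. Set
\[
\hat m_-=\frac{m_-+\Re m_+(i)}{\Im m_+(i)},\qquad \hat m_+=\frac{m_+-\Re m_+(i)}{\Im m_+(i)} .
\]
Then $\hat m_+(i)=i$ and $\hat m_-(i)\to i$, so both sequences are normal families whose limit points map $\C_+$ into $\C_+$. Along any convergent subsequence the limits satisfy $\hat m_-=-\overline{\hat m_+}$. One side is holomorphic and the other is antiholomorphic, so both are equal to $i$. Since $m_\pm(\bar z)=\overline{m_\pm(z)}$, it follows that
\begin{equation}\label{T}
T_N(z,w):=\frac{m_-(z)+m_+(w)}{m_-(w)+m_+(w)}\longrightarrow\begin{cases}1&\text{if }\Im z\,\Im w>0,\\0&\text{if }\Im z\,\Im w<0,\end{cases}
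\end{equation}
locally uniformly on $(\C\setminus\R)^2$.

Let $D(z)=\prod_j(z-\lambda_j)/p_{N-1}(z)$. We use the known formula for averages of ratios of characteristic polynomials \cite{SF,BOS}:
\begin{equation}\label{ratio}
\E\prod_{l=1}^n\frac{D(z_l)}{D(w_l)}=\det\Big[\frac{T_N(z_k,w_l)}{z_k-w_l}\Big]\Big/\det\Big[\frac1{z_k-w_l}\Big].
\end{equation}
Here is a short derivation. Evaluate the functions $g_{w_1},\dots,g_{w_n},p_0,\dots,p_{N-1}$ at the points $z_1,\dots,z_n,\lambda_1,\dots,\lambda_N$. The resulting Cauchy--Vandermonde determinant equals
\[
\det\Big[\frac1{z_k-w_l}\Big]\,\det\big[p_{j-1}(\lambda_i)\big]\,\prod_{i,l}\frac{z_l-\lambda_i}{w_l-\lambda_i}.
\]
Multiply by $\det[p_{j-1}(\lambda_i)]/N!$ and integrate over the $\lambda_i$. By Andr\'eief's identity and a Schur complement, the result is $\det[L(z_k,w_l)]$, where $L(z,w)=g_w(z)-\int K(z,x)g_w(x)d\nu(x)$. By \eqref{CD},
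\[
(z-w)L(z,w)=a\,p_{N-1}(z)q_{N-1}(w)\big(m_-(z)+m_+(w)\big).
\]
The left-hand side tends to $1$ as $z\to w$, so the right-hand side equals $T_N(z,w)p_{N-1}(z)/p_{N-1}(w)$. This gives \eqref{ratio}.

Now take $z_l$ and $w_l$ in the same half-plane for each $l$. By \eqref{T}, the matrix in the numerator of \eqref{ratio} becomes block diagonal as $N\to\infty$. Cauchy's determinant formula then gives
\begin{equation}\label{limit}
\E\prod_{l=1}^n\frac{D(z_l)}{D(w_l)}\longrightarrow\prod_{k:\,\Im w_k>0}\ \prod_{l:\,\Im w_l<0}\Big(1-\frac{(z_k-w_k)(z_l-w_l)}{(z_k-z_l)(w_k-w_l)}\Big).
\end{equation}
The convergence is locally uniform where the $2n$ variables are distinct. Both sides are holomorphic, so Cauchy's formula on products of disjoint circles shows that it is locally uniform without this restriction.

Apply $\partial_{z_1}\cdots\partial_{z_n}$ to \eqref{limit} at $z=w$. On the left we obtain $\E\prod_l(D'/D)(w_l)$. On the right we obtain the sum, over all pairings of $\{1,\dots,n\}$, of the products of the covariances \eqref{cov}. This is Wick's formula, and $(D'/D)(w)$ equals $-\Xi_Ng_w$ up to a deterministic term. By the method of moments, \eqref{clt} holds for every real-valued linear combination of the functions $g_w$, $w\notin\R$.

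These combinations are dense in $H^s(\R)$, because an element of $H^{-s}(\R)$ whose Cauchy transform vanishes off $\R$ is zero. Lemma~\ref{l:Hs} and \eqref{approx} complete the proof.\qed

\subsection{From the local scale to mesoscopic scales}\label{s:propagation}

Fix $z_0\in\C_+$. Let $\phi$ map $\C_+$ conformally onto the unit disc and send $-\overline{m_+(z_0)}$ to $0$. The function
\begin{equation}\label{u}
u=\phi(m_-)-\phi(-\overline{m_+})
\end{equation}
is the difference of a holomorphic and an antiholomorphic function, so it is harmonic on $\C_+$. If $\alpha$ and $\beta$ denote the values of its two terms at a point, then $r=|\alpha-\beta|/|1-\alpha\bar\beta|$ at that point. Therefore
\begin{equation}\label{ur}
|u|\le2r\le2\quad\text{on }\C_+,\qquad|u(z_0)|=r(z_0).
\end{equation}

\begin{lemma}\label{l:mean}
Let $z_0\in\C_+$ and $h=\Im z_0$.
\begin{itemize}
\item[(a)] For $0<y<h$, we have $r(z_0)\le2\int P_{z_0-iy}(x)\,r(x+iy)\,dx$.
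\item[(b)] Let $\epsilon>0$ and $R\ge1$, and let $F\subset\R$ be a Borel set. Suppose that for each $t\in F$ there is an integer $k$ with $2^{-k}\le h/2$ such that $r(x+i2^{-k})\le\epsilon$ whenever $|x-t|\le R2^{-k}$. Then, with an absolute constant $C$,
\[
r(z_0)\le2\epsilon+2\int_{\R\setminus F}P_{z_0}(x)\,dx+CR^{-1/2}.
\]
\end{itemize}
\end{lemma}

\proof Part (a) follows from \eqref{ur} and Poisson's formula for $u$ in the half-plane $\Im z>y$.

For (b), let $Z$ be a Cauchy process started at $\Re z_0$, so that its increment over a time $t$ has density $P_{it}$. For $2^{-k}\le h/2$, put $X_k=Z(h-2^{-k})$, and put $X=Z(h)$. Then $u(X_k+i2^{-k})$ is a bounded martingale with mean $u(z_0)$. Stop it at the first $k$ with $r(X_k+i2^{-k})\le\epsilon$, and let $\Omega$ be the event that there is no such $k$. By \eqref{ur}, $r(z_0)\le2\epsilon+2\mathbb P(\Omega)$.

Split $F$ into Borel sets $F_k$ according to the least $k$ for which the hypothesis holds. On $\Omega\cap\{X\in F_k\}$ we have $|X-X_k|>R2^{-k}$. This last event has probability at most $1/R$. The increment $X-X_k$ is independent of $X_k$, and the density of $X_k$ is at most $1/h$. Hence, if $W$ is the interval of length $h\sqrt R$ centred at $\Re z_0$,
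\[
\mathbb P(\Omega)\le\mathbb P(X\notin F)+\mathbb P(X\notin W)+\sum_k\frac{|F_k\cap W|}{hR}.
\]
Since $X$ has density $P_{z_0}$, the claim follows.\qed

\begin{proposition}\label{p:prop}
Let $\Lambda$ be the set of points $x$ for which there are positive numbers $\epsilon_N=O(1/N)$ such that
\begin{equation}\label{micro}
\limsup_{N\to\infty}r_N(x+\epsilon_N\zeta)\le e^{-2\pi\Im\zeta}\qquad\text{for all }\zeta\in\C_+ .
\end{equation}
For almost every $x_0\in\Lambda$, we have $r_N(x_0+\eta_N\zeta)\to0$ for all mesoscopic scales and all $\zeta\in\C_+$.
\end{proposition}

\proof For $m,n\ge1$, let $F_{m,n}$ be the Borel set of points $t$ with the following property: for every $N\ge n$, there is an integer $k$ with $2^{-k}\le n/N$ such that $r_N(x+i2^{-k})\le1/m$ whenever $|x-t|\le m2^{-k}$.

By \eqref{lip}, the bound \eqref{micro} is locally uniform in $\zeta$. Choose $A$ with $e^{-2\pi A}<1/m$, and take $2^{-k}\in[A\epsilon_N,2A\epsilon_N]$. This shows that, for each $m$, every point of $\Lambda$ belongs to $F_{m,n}$ for some $n$.

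We discard the null set of points that belong to some $F_{m,n}$ without being a density point of it. Let $x_0$ be one of the remaining points of $\Lambda$, let $x_0\in F_{m,n}$, and put $z_0=x_0+\eta_N\zeta$. Since $N\eta_N\to\infty$, lemma~\ref{l:mean}(b) applies for large $N$ with $F=F_{m,n}$, $\epsilon=1/m$ and $R=m$. Since $z_0\to x_0$ non-tangentially, the integral of $P_{z_0}$ over $\R\setminus F_{m,n}$ tends to $0$. Thus $\limsup r_N(z_0)\le Cm^{-1/2}$ for every $m$.\qed\\

\noindent{\it Proof of theorem~\ref{thm:general}(ii).} If the sine-kernel limit holds at $x$, then \eqref{r}, \eqref{var} and \eqref{sine} give
\[
\liminf_{N\to\infty}\big(1-r_N(x+\epsilon_N\zeta)^2\big)\ge\frac{2(\Im\zeta)^2}{\pi^2}\iint\frac{\sin^2\pi(\xi-\xi')}{|\xi-\zeta|^2|\xi'-\zeta|^2}d\xi d\xi'=1-e^{-4\pi\Im\zeta}.
\]
So $x\in\Lambda$, and we apply proposition~\ref{p:prop} and part (i).\qed\\

\noindent{\it Proof of corollary~\ref{thm:fixed}.} Let $x$ be a Lebesgue point of $\nu$ with $0<w(x)<\infty$, and put $\epsilon_N=1/(w(x)K_N(x,x))$. Eichinger, Luki\'c and Simanek \cite[Thm.~1.2 and the remark following it]{ELS} proved that, at every such point,
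\[
\frac{K_N(x+\epsilon_N\xi,x+\epsilon_N\xi')}{K_N(x,x)}\longrightarrow\frac{\sin\pi(\xi-\xi')}{\pi(\xi-\xi')}\qquad\text{locally uniformly.}
\]
The bound $\epsilon_N=O(1/N)$ is classical \cite{MNT}, and it can be seen as follows. Suppose that $\nu$ is supported in $[x-b,x+b]$, and let $n\in\{N-1,N\}$ be odd. If $\mathsf T_n$ is the Chebyshev polynomial, then $p(t)=b\,\mathsf T_n((t-x)/b)/(n(t-x))$ belongs to $\Pol_N$. It satisfies $|p(x)|=1$ and $|p(t)|\le C/(1+n|t-x|)$ on the support of $\nu$. As $\nu([x-\delta,x+\delta])=O(\delta)$, we get $\|p\|_{L^2(\nu)}^2=O(1/N)$, and so $K_N(x,x)\ge cN$.

Finally, the measure $\nu(x+\epsilon_N\,\cdot)/(\epsilon_Nw(x))$ converges vaguely to Lebesgue measure. Hence \eqref{sine} holds at $x$, and theorem~\ref{thm:general}(ii) applies.\qed

\section{Unitary invariant ensembles}\label{s:UIE}

\subsection{General context}\label{s:context}

Throughout this section, $V$ is locally Lipschitz and satisfies \eqref{growth}, and $d\nu_N=e^{-NV}dx$. Let $S$ be the support of $\mu_V$, which is compact, and set
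\[
U(z)=\int\log|z-t|\,d\mu_V(t),\qquad G(z)=\int\frac{d\mu_V(t)}{z-t}=\partial_xU-i\partial_yU .
\]
Because $V$ is continuous, $U$ is continuous on $\C$, and there is a constant $\ell$ such that
\[
\Psi:=V-2U-\ell\ge0\ \text{ on }\R,\qquad\Psi=0\ \text{ on }S .
\]
These conditions characterize $\mu_V$; see \cite[Chap.~I]{ST}. Let $L$ be the Lipschitz constant of $V$ on $S_1=[\min S-1,\max S+1]$.

We claim that $2U$ is $L$-Lipschitz on $\R$. On $S$ we have $2U=V-\ell$. On a component of $\R\setminus S$, the function $U$ is concave. Since $\Psi\ge0$, we have $2U'\le L$ at a finite left endpoint of the component and $2U'\ge-L$ at a finite right endpoint. On the two unbounded components, $U$ is also monotone. Hence $2|U'|\le L$ off $S$, and the claim follows. In particular,
\begin{equation}\label{Psi}
0\le\Psi\le2L\dist(\cdot,S)\qquad\text{on }S_1 .
\end{equation}

On $\C_+$, the function $\Re G$ is the Poisson integral of $U'\in L^2\cap L^\infty(\R)$. So $G$ belongs to the Hardy space $H^2(\C_+)$, and $\mu_V$ has a density $\varrho_V\in L^2(\R)$. The gradient estimate for bounded harmonic functions gives
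\begin{equation}\label{bloch}
|\Re G|\le L/2,\qquad|G(z)-G(z')|\le CL\,d(z,z')\qquad\text{on }\C_+ .
\end{equation}
As $|G(x+i)|\le1$, it follows that $|U(z)-U(x)|\le C_L|z-x|^{1/2}$ for $x\in\R$ and $|z-x|\le1$.

For a non-zero polynomial $q$ of degree at most $N$, let
\[
h_q=\log|q|-NU-N\ell/2 .
\]
This function is subharmonic off $S$ and bounded above. On $\R$ it satisfies $2h_q=\log(|q|^2e^{-NV})+N\Psi$.

\begin{lemma}\label{l:nik}
We have $\sup_\C e^{2h_q}\le CN^2\int_{S_1}|q|^2e^{-NV}dx$, where $C$ depends only on $L$.
\end{lemma}

\proof By the maximum principle, the supremum is attained at some $x\in S$, and it equals $|q(x)|^2e^{-NV(x)}$. For $|z-x|\le N^{-2}$ we get $|q(z)|\le|q(x)|e^{N(U(z)-U(x))}\le C|q(x)|$. By Cauchy's estimate, $|q|\ge|q(x)|/2$ on an interval of length $cN^{-2}$ around $x$. On this interval, $e^{-NV}\ge ce^{-NV(x)}$.\qed

\subsection{The local asymptotics}

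We call a bounded real sequence $x_N$ \textbf{regular with density} $\varrho>0$ if
\begin{gather}
\Im G(x_N+\zeta/N)\longrightarrow-\pi\varrho\qquad\text{for all }\zeta\in\C_+,\label{reg1}\\
\lim_{\delta\to0}\limsup_{N\to\infty}\int_{|x-x_N|<\delta}\frac{\Psi(x)}{(x-x_N)^2}dx=0 .\label{reg2}
\end{gather}
There are two cases of interest, both with $\varrho=\varrho_V(x_0)$.
\begin{itemize}
\item If $x_0\in J_V$, then every sequence $x_N\to x_0$ is regular. Indeed, $-\Im G/\pi$ is the Poisson integral of $\varrho_V$, and $\Psi$ vanishes near $x_0$.
\item For $\mu_V$-almost every $x_0$, the constant sequence $x_N=x_0$ is regular. Condition \eqref{reg1} follows from Fatou's theorem. Condition \eqref{reg2} follows from \eqref{Psi} and Marcinkiewicz's theorem \cite[Chap.~I, \S2.3]{Ste}, which states that $\int_{|t|<1}\dist(x_0+t,S)\,t^{-2}dt<\infty$ for almost every $x_0\in S$.
\end{itemize}

\begin{proposition}\label{p:micro}
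Let $x_N$ be regular with density $\varrho$, let $\zeta_0\in\C_+$, and put $z_N=x_N+\zeta_0/N$. Then
\begin{equation}\label{rmicro}
\limsup_{N\to\infty}r_N(z_N)\le e^{-2\pi\varrho\Im\zeta_0}.
\end{equation}
If $x_N\to x_0\in J_V$, then for each $A>0$ we also have
\begin{equation}\label{sup}
\limsup_{N\to\infty}\ \sup_{|x-x_N|\le A/N}e_{m_+(z_N)}(x)\,e^{-NV(x)}<\infty .
\end{equation}
\end{proposition}

\proof We bound the two factors in \eqref{KD} from below. It suffices to prove the claims along a further subsequence of any given subsequence, so we extract subsequences freely.

By \eqref{bloch} and \eqref{reg1}, we may assume that $G(x_N+\zeta/N)\to v-i\pi\varrho$ locally uniformly on $\C_+$, for some real constant $v$. Let $U_N(\zeta)=N\big(U(x_N+\zeta/N)-U(x_N)\big)$. By \eqref{bloch},
\begin{equation}\label{grad}
|\nabla U_N(\zeta)|\le C\big(1+d(\zeta,i)\big),\qquad\zeta\in\C_+ .
\end{equation}
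This bound is integrable along vertical segments down to $\R$. Hence
\begin{equation}\label{UN}
U_N(\zeta)\longrightarrow v\Re\zeta+\pi\varrho|\Im\zeta|\qquad\text{locally uniformly on }\C .
\end{equation}
Taking Laplacians, we see that $N\mu_V(x_N+\cdot/N)$ converges vaguely to $\varrho\,d\xi$.

\medskip
\noindent{\it Step 1: lower bound for $\mathcal D$.} We use Jensen's inequality, in the spirit of \cite{MNT}. Let $q$ be the multiple of $E_{z_N}$ with $\int P_{z_N}|q|^2e^{-NV}dx=1$. Since $P_{z_N}\ge c/N$ on $S_1$, lemma~\ref{l:nik} gives $h_q\le C\log N$ on $\C$.

Let $z=x_N+\zeta/N$, with $\zeta$ in a bounded subset of $\C_+$. By subharmonicity, $h_q(z)\le\int P_zh_q$. Fix $\delta>0$, let $I=(x_N-\delta,x_N+\delta)$, and let $\theta=\int_IP_z=1-O(1/(N\delta))$. We apply Jensen's inequality on $I$, together with $P_z\le e^{d(\zeta,\zeta_0)}P_{z_N}$, and obtain
\begin{equation}\label{jensen}
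2h_q(z)\le\theta\log\frac{e^{d(\zeta,\zeta_0)}}\theta+N\int_IP_z\Psi\,dx+\frac{C\log N}{N\delta}.
\end{equation}
Take $\zeta=\zeta_0$ and note that $NP_{z_N}(x)\le C(x-x_N)^{-2}$. Letting $N\to\infty$ and then $\delta\to0$, we get $\limsup h_q(z_N)\le0$ by \eqref{reg2}. By \eqref{KD}, this means that
\begin{equation}\label{D}
\mathcal D(z_N)\ge(1-o(1))\frac{\pi N}{\Im\zeta_0}\,e^{-2NU(z_N)-N\ell}.
\end{equation}

If $x_N\to x_0\in J_V$, we can fix $\delta$ so that $\Psi=0$ on $I$ for large $N$. Then \eqref{jensen}, and the same argument in the lower half-plane, give $h_q(x_N+\zeta/N)\le C+\frac12\big|\log|\Im\zeta|\big|$ for bounded $\zeta$. Let $|x-x_N|\le A/N$. Averaging $\log|q|$ over the circle of radius $1/N$ around $x$ and using \eqref{UN}, we get $h_q(x)\le C$. Since $e_{m_+(z_N)}=|q|^2/\pi$ by \eqref{mass}, this proves \eqref{sup}.

\medskip
\noindent{\it Step 2: a polynomial adapted to the weight.} Choose $t_1<\dots<t_N$ with $N\mu_V((-\infty,t_j])=j-\frac12$, and let $B(z)=\prod_j(z-t_j)$. The function $n(t)=\#\{j:t_j\le t\}-N\mu_V((-\infty,t])$ has compact support, and $|n|\le1/2$. Integration by parts gives
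\[
H(z):=\log|B(z)|-NU(z)=\Re\int\frac{n(t)}{z-t}dt,\qquad\text{so}\qquad|\nabla H(z)|\le\frac\pi{2\Im z}\quad\text{on }\C_+ .
\]
Consider the entire functions $b_N(\zeta)=e^{-NU(x_N)-H(x_N+i/N)}e^{-v\zeta}B(x_N+\zeta/N)$. They satisfy
\begin{equation}\label{b1}
\big|\log|b_N(\zeta)|+v\Re\zeta-U_N(\zeta)\big|\le\tfrac\pi2\,d(\zeta,i),\qquad\zeta\in\C_+ .
\end{equation}
Because $B$ has real zeros, $|b_N(\xi+iy)|$ is an increasing function of $|y|$. Hence the $b_N$ are locally bounded on $\C$. Also, \eqref{grad} gives $U_N(\xi+i)-U_N(\xi)\le C\log(2+|\xi|)$. So there is an integer $m\ge1$, independent of $N$, such that
\begin{equation}\label{b2}
|b_N(\xi)|\,e^{v\xi-U_N(\xi)}\le C(1+|\xi|)^m,\qquad\xi\in\R .
\end{equation}

We may assume that $b_N\to b$ locally uniformly. By \eqref{UN} and \eqref{b1},
\[
\big|\log|b(\zeta)|-\pi\varrho\Im\zeta\big|\le\tfrac\pi2\,d(\zeta,i)\qquad\text{on }\C_+ .
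\]
In particular, $b\not\equiv0$ and $b$ has exponential type. The rescaled measure converges to $\varrho\,d\xi$, so by Hurwitz's theorem the zeros of $b$ are simple and form a progression $\mathcal Z=\xi_0+\varrho^{-1}\mathbb Z$. By Hadamard's theorem, $b(\zeta)=e^{c_0+c_1\zeta}\sin\pi\varrho(\zeta-\xi_0)$, and the last display forces $c_1=0$.

\medskip
\noindent{\it Step 3: lower bound for $\mathcal K$.} Let $\mathcal Z'\subset\mathcal Z$ be finite, and let $Q\neq0$ be a polynomial of degree at most $|\mathcal Z'|-m-1$. For $\tau\in\mathcal Z'$, let $\tau_N\to\tau$ be zeros of $b_N$. Set
\[
\varphi(\zeta)=\frac{b(\zeta)Q(\zeta)}{\prod_{\tau\in\mathcal Z'}(\zeta-\tau)},\qquad\varphi_N(\zeta)=\frac{b_N(\zeta)Q(\zeta)}{\prod_{\tau\in\mathcal Z'}(\zeta-\tau_N)} .
\]
Then $\varphi_N\to\varphi$ locally uniformly, and $p(x_N+\zeta/N)=e^{v\zeta}\varphi_N(\zeta)$ defines an element $p$ of $\Pol_N$. Since $\Psi\ge0$,
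\[
Ne^{2NU(x_N)+N\ell}\int|p|^2e^{-NV}dx\le\int|\varphi_N(\xi)|^2e^{2v\xi-2U_N(\xi)}d\xi\longrightarrow\|\varphi\|_{L^2}^2 .
\]
The limit follows from \eqref{UN}, because by \eqref{b2} the integrand is $O(\xi^{-2})$ uniformly in $N$. Using \eqref{UN} at $\zeta_0$, we deduce that
\begin{equation}\label{K}
\liminf_{N\to\infty}N^{-1}e^{-2NU(z_N)-N\ell}\,\mathcal K(z_N)\ge e^{-2\pi\varrho\Im\zeta_0}\,\frac{|\varphi(\zeta_0)|^2}{\|\varphi\|_{L^2}^2}.
\end{equation}

The functions $b(\zeta)/(\zeta-\tau)$, $\tau\in\mathcal Z$, have equal norms and form an orthogonal basis of the Paley--Wiener space of type $\pi\varrho$. In this basis, the functions $\varphi$ correspond to the finitely supported sequences $(c_\tau)$ with $\sum c_\tau\tau^j=0$ for $0\le j<m$. These sequences are dense in $\ell^2$, since a sequence orthogonal to all of them is a polynomial in $\tau$. Hence the supremum of $|\varphi(\zeta_0)|^2/\|\varphi\|_{L^2}^2$ is the diagonal value $\sinh(2\pi\varrho\Im\zeta_0)/(2\pi\Im\zeta_0)$ of the reproducing kernel. Multiplying \eqref{D} and \eqref{K}, we obtain
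\[
\liminf_{N\to\infty}\big(1-r_N(z_N)^2\big)\ge1-e^{-4\pi\varrho\Im\zeta_0},
\]
which is \eqref{rmicro}.\qed

\begin{lemma}\label{l:bulk}
Let $x_0\in J_V$ and $\epsilon>0$. There are $A,\delta>0$ such that, for large $N$, we have $r_N(z)\le\epsilon$ whenever $|z-x_0|\le\delta$ and $\Im z\ge A/N$.
\end{lemma}

\proof Choose $A$ with $e^{-\pi\varrho_V(x_0)A}<\epsilon/4$. The bound \eqref{rmicro} holds for every sequence $x_N\to x_0$. Hence there is $\delta_0>0$ such that $r_N(x+iA/(2N))\le\epsilon/4$ for $|x-x_0|\le\delta_0$ and large $N$. Now apply lemma~\ref{l:mean}(a), with $\delta$ small compared to $\epsilon\delta_0$.\qed\\

\noindent{\it Proof of theorem~\ref{thm:main}(iii).} By \eqref{rmicro}, condition \eqref{micro} holds at $\mu_V$-almost every $x$, with $\epsilon_N=1/(N\varrho_V(x))$. As $\mu_V$ is absolutely continuous, proposition~\ref{p:prop} gives $r_N(x_0+\eta_N\zeta)\to0$ for $\mu_V$-almost every $x_0$. For $x_0\in J_V$, the same limit follows from lemma~\ref{l:bulk}. We conclude by theorem~\ref{thm:general}(i).\qed

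\subsection{Variance estimates in the bulk}

Lemma~\ref{l:Hs} misses the exponent $1/2$. We reach it by showing that $m_+$ is a strict hyperbolic contraction near the bulk.

\begin{proposition}\label{p:local}
Let $x_0\in J_V$. There are an interval $I$ centred at $x_0$ and a constant $C$ such that, for large $N$, we have $\Var[\Xi_Nf]\le C\sigma(f)^2$ for all $f$ supported in the middle half of $I$.
\end{proposition}

\proof Suppose that $r\le\epsilon$ on the disc of radius $\Im z_0/2$ around $z_0$. The harmonic function \eqref{u} is bounded by $2\epsilon$ on this disc, so
\[
\frac{|m_+'(z_0)|}{2\Im m_+(z_0)}=|\bar\partial u(z_0)|\le\frac{C\epsilon}{\Im z_0}.
\]
By lemma~\ref{l:bulk}, we can therefore choose $A$ and $I$ such that, for large $N$,
\begin{equation}\label{contract}
\frac{\Im z\,|m_+'(z)|}{\Im m_+(z)}\le\frac12\qquad\text{if }\Re z\in I\text{ and }A/N\le\Im z\le|I| .
\end{equation}
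The bound \eqref{sup} holds for every sequence $x_N\to x_0$. So, after shrinking $I$, we also have $e_{m_+(x+iA/N)}(t)e^{-NV(t)}\le C$ for $x\in I$, $|t-x|\le A/N$ and large $N$.

For an interval $J\subset I$ with centre $x_J$, set
\[
z_J=x_J+i\max(|J|,A/N),\qquad W_J=e_{m_+(z_J)}\,e^{-NV}.
\]
Then $\int_JW_J\le C|J|$. This follows from \eqref{mass} if $|J|\ge A/N$, and from the preceding pointwise bound otherwise. For $J'\subset J$, we join $z_J$ to $z_{J'}$ by a horizontal segment followed by a vertical one. By \eqref{contract}, $d(m_+(z_J),m_+(z_{J'}))\le\frac12\big(1+\log(|J|/|J'|)\big)$. Thus \eqref{e} gives
\begin{equation}\label{frostman}
\int_{J'}W_J\le C\sqrt{|J|\,|J'|}\qquad\text{for }J'\subset J\subset I .
\end{equation}

Let $f_J$ be the mean of $f$ on $J$, and let $\Delta(J)^2=|J|^{-2}\iint_{J^2}|f(x)-f(y)|^2dxdy$. Let $\mathscr H(J)$ consist of $J$ and of all intervals obtained from it by repeated halving. For almost every $t\in J$, let $J=J_0\supset J_1\supset\cdots$ be the members of $\mathscr H(J)$ that contain $t$. Telescoping the means and applying the Cauchy--Schwarz inequality, we get
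\[
|f(t)-f_J|^2\le C\Big(\sum_n\Delta(J_n)\Big)^2\le C\sum_n2^{n/4}\Delta(J_n)^2 .
\]
Together with \eqref{frostman}, this yields
\begin{equation}\label{trace}
\frac1{|J|}\int_J|f-f_J|^2W_J\le C\sum_{J'\in\mathscr H(J)}\Big(\frac{|J'|}{|J|}\Big)^{1/4}\Delta(J')^2 .
\end{equation}

Fix $k_0\ge0$ with $2^{1-k_0}\le|I|/4$. Every $J\in\mathcal J_k$ with $k\ge k_0$ that meets the support of $f$ lies in $I$. By \eqref{e}, the pairs $(x,y)\in J^2$ with $|x-y|\ge|J|/4$ contribute to \eqref{var} at most $C$ times the left-hand side of \eqref{trace}. The members of $\mathscr H(J)$ belong to $\mathcal J=\bigcup_k\mathcal J_k$, and each of them lies in at most two members of any $\mathcal J_k$. So the pairs with $|x-y|\le2^{-k_0}$ contribute at most
\[
C\sum_{J'\in\mathcal J}\Delta(J')^2\le C\sigma(f)^2 .
\]
Here we used that the sum of $|J'|^{-2}$ over all $J'\in\mathcal J$ containing $x$ and $y$ is at most $C|x-y|^{-2}$.

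By \eqref{e} and \eqref{mass} at $z_I$, the pairs with $|x-y|>2^{-k_0}$ contribute at most $C\int_If^2W_I$. Since $f$ vanishes on half of $I$, we have $|f_I|\le C\Delta(I)$. By \eqref{trace} with $J=I$, this last contribution is also at most $C\sigma(f)^2$.\qed\\

\noindent{\it Proof of theorem~\ref{thm:main}(ii).} The mollifications $f_j$ of $f$ are smooth, are supported in a fixed compact set, and satisfy $\sigma(f-f_j)\to0$. Part (iii) applies to each $f_j$. As $\sigma$ is invariant under affine maps, proposition~\ref{p:local} gives \eqref{approx}.\qed

\subsection{Variance estimates up to the edges}

We now assume that $V$ is real-analytic. By \cite{DKM}, the set $S$ is a finite union of disjoint compact intervals, which we call bands, and $\varrho_V^2$ agrees on $S$ with a non-zero real-analytic function. On each band, $\varrho_V$ is therefore comparable to a finite product $\prod|x-a_i|^{\gamma_i}$ with $\gamma_i>0$. It follows that, for some $\gamma\ge1$ and all intervals $J'\subset J$ contained in one band, the measure $\mu=\mu_V$ satisfies
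\begin{equation}\label{doubling}
c\Big(\frac{|J'|}{|J|}\Big)^\gamma\le\frac{\mu(J')}{\mu(J)}\le C\,\frac{|J'|}{|J|}.
\end{equation}
This is all that we use about $V$. Our plan is to compare $e^{-NV}$ with a weight $|B|^{-2}$, where $B$ is a polynomial. We obtain $B$ by discretization at barycentres, a standard device in weighted approximation \cite{Tot}.

\begin{lemma}\label{l:disc}
Let $\mu$ be a measure of integer mass $n\ge1$ on a compact interval, which satisfies \eqref{doubling}. There are points $\zeta_1,\dots,\zeta_n$ in the open lower half-plane such that
\[
\sup_{x\in\R}\Big|\sum_j\log|x-\zeta_j|-\int\log|x-t|\,d\mu(t)\Big|\le C',
\]
where $C'$ depends only on the constants in \eqref{doubling}.
\end{lemma}

\proof Cut the interval into consecutive intervals $I_1,\dots,I_n$ of mass $1$, with lengths $\delta_j$ and barycentres $t_j$. Put $\zeta_j=t_j-i\delta_j$. Then
\begin{equation}\label{term}
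\Big|\log|x-\zeta_j|-\int_{I_j}\log|x-t|\,d\mu(t)\Big|\le\frac{C\delta_j^2}{(\delta_j+|x-t_j|)^2}.
\end{equation}
For $|x-t_j|\ge2\delta_j$, this is Taylor's formula at $t_j$. For $|x-t_j|<2\delta_j$, it holds because the density of $\mu$ on $I_j$ is at most $C/\delta_j$.

To sum the right-hand sides of \eqref{term}, we may assume that $x$ lies in some $I_k$. By symmetry, it is enough to consider $j=k+i$ with $i\ge1$. Let $s_i=\delta_{k+1}+\dots+\delta_{k+i}$, with $\delta_j=0$ for $j>n$. Then $\delta_j+|x-t_j|\ge s_i$. The two inequalities in \eqref{doubling} give $\delta_j/s_i\le Ci^{-1/\gamma}$ and $s_{2i}\le Cs_i$. Hence the terms with $2^l\le i<2^{l+1}$ add up to at most $C2^{-l/\gamma}s_{2^{l+1}}/s_{2^l}\le C2^{-l/\gamma}$. This is summable in $l$.\qed\\

\noindent{\it Proof of theorem~\ref{thm:main}(i).} For large $N$, multiply $N\mu_V$ by a constant on each band, so that the masses of the bands become positive integers with sum $N$ and each mass changes by at most $1$. Call the resulting measure $\mu$. The difference $\mu-N\mu_V$ has total mass zero and a uniformly bounded density. So its logarithmic potential is uniformly bounded on $\C$. Because the masses are integers,
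\[
W(z)=\exp\int\log(z-t)\,d\mu(t)
\]
is single-valued, holomorphic and non-zero on $\C\setminus S$. It satisfies $W(z)\sim z^N$ at infinity and $|W|\asymp e^{NU}$. Lemma~\ref{l:disc}, applied to each band, gives a polynomial $B$ of degree $N$ with all its zeros in the lower half-plane and $|B|\asymp|W|$ on $\R$. Let $w=e^{N\ell-NV}$ and $w_0=|B|^{-2}$. Then
\begin{equation}\label{comp1}
w\le Cw_0\ \text{ on }\R,\qquad w\ge cw_0\ \text{ on }S .
\end{equation}

For $p\in\Pol_N$, the function $F=p/W$ is bounded and holomorphic off $S$, and it vanishes at infinity. So it is the Cauchy integral of its jump across $S$, and this jump has modulus at most $2|p|/|W|$. Since the Hilbert transform is bounded on $L^2(\R)$, we get $\int_{\R\setminus S}|F|^2\le C\int_S|p|^2|W|^{-2}$. Thus
\begin{equation}\label{comp2}
\|p\|_{L^2(w_0)}\le C\|p\|_{L^2(w)}\qquad\text{for }p\in\Pol_N .
\end{equation}

Let $f$ be bounded. By \eqref{var}, $\Var[\Xi_Nf]$ is the squared Hilbert--Schmidt norm of the map $p\mapsto fp$ from $\Pol_N\subset L^2(w)$ to the quotient space $L^2(w)/\Pol_N$. This map factors as
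\[
\big(\Pol_N,\|\cdot\|_{L^2(w)}\big)\longrightarrow\big(\Pol_N,\|\cdot\|_{L^2(w_0)}\big)\overset{f}{\longrightarrow}L^2(w_0)/\Pol_N\longrightarrow L^2(w)/\Pol_N .
\]
The first and last arrows are induced by the identity. Their norms are at most $C$, by \eqref{comp2} and \eqref{comp1}. Hence
\[
\Var[\Xi_Nf]\le C\|(1-\Pi_0)f\Pi_0\|_{HS}^2,
\]
where $\Pi_0$ is the orthogonal projection of $L^2(\R)$ onto $\{p/B:p\in\Pol_N\}$. This space is the model space $H^2\ominus\Theta H^2$ of the Blaschke product $\Theta(z)=\overline{B(\bar z)}/B(z)$. So the kernel of $\Pi_0$ is $(1-\Theta(x)\overline{\Theta(y)})/(2\pi i(y-x))$, whose modulus is at most $1/(\pi|x-y|)$. It follows that
\[
\|(1-\Pi_0)f\Pi_0\|_{HS}^2=\tfrac12\|f\Pi_0-\Pi_0f\|_{HS}^2\le2\sigma(f)^2 .
\]
This proves \eqref{global} for bounded $f$.

In general, $\sigma(f)<\infty$ implies that $\int f^2(1+x^2)^{-1}dx<\infty$, so \eqref{var} remains valid. Truncating $f$ does not increase $\sigma(f)$, and \eqref{global} follows by monotone convergence.

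Finally, Schwartz functions are dense for the seminorm $\sigma$, and part (iii) applies to them. By affine invariance of $\sigma$, the bound \eqref{global} gives \eqref{approx}, and hence \eqref{clt}.\qed

\appendix
\section{A counterexample for smooth potentials}\label{s:counter}

We prove proposition~\ref{thm:counter} by adding a sequence of very narrow wells to the potential. Each well will be occupied with probability about $1/2$ for one value of $N$.

For $k\ge1$, let $y_k=2+2^{-k}$ and $R_k=2^{-k-2}$. Let $J_k\subset J_k'\subset I_k$ be the closed intervals centred at $y_k$ with radii $e^{-k}R_k/2$, $e^{-k}R_k$ and $R_k$. The intervals $I_k$ are disjoint. The function
\[
h_k(x)=\min\Big(1,\frac1k\log^+\frac{R_k}{|x-y_k|}\Big)
\]
equals $1$ on $J_k'$ and vanishes outside $I_k$. Its radial extension to the plane has Dirichlet integral $2\pi/k$, so $\sigma(h_k)^2=O(1/k)$.

Let $\mu_0$ be a probability measure whose density is $C^\infty$, positive on $(-1,1)$ and zero elsewhere. Let $\mu_k$ be its affine copy on $J_k$. Choose a smooth function $\Psi_0\ge0$ that equals $x^2$ for large $|x|$ and vanishes exactly on $[-1,1]\cup\{2\}\cup\bigcup_kJ_k$. Choose smooth functions $\chi_k\ge0$ that are supported in $I_k$ and positive on $J_k$. For a sequence $t$ with $|t_k|\le\epsilon_k$, set
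\[
\mu^t=\mu_0+\sum_kt_k^+(\mu_k-\mu_0),\qquad V^t(x)=2\int\log|x-y|\,d\mu^t(y)+\Psi_0(x)+\sum_kt_k^-\chi_k(x).
\]
If the numbers $\epsilon_k>0$ decrease fast enough, then $V^t$ is smooth, and its Lipschitz constant on $[-5,5]$ is bounded uniformly in $t$. By the characterization in section~\ref{s:context}, its equilibrium measure is $\mu^t$, and $\Psi=\Psi_0+\sum t_k^-\chi_k$. In particular, $0\in J_{V^t}$. Lemma~\ref{l:nik} shows that, uniformly in $t$, the one-point function satisfies
\begin{equation}\label{intensity}
K_N(x,x)e^{-NV^t(x)}\le CN^2e^{-N\Psi(x)}.
\end{equation}

Suppose that $t_1,\dots,t_{k-1}$ have been chosen. Set $t_j=0$ for $j>k$ for the moment, and let $t_k$ vary in $[-\epsilon_k,\epsilon_k]$. As $N\to\infty$, the following statements hold.
\begin{itemize}
\item By \eqref{intensity}, the probability that $I_k\setminus J_k'$ contains an eigenvalue tends to $0$, uniformly in $t_k$.
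\item If $t_k=-\epsilon_k$, the probability that $J_k'$ contains an eigenvalue tends to $0$, again by \eqref{intensity}.
\item If $t_k=\epsilon_k$, this probability tends to $1$, because the empirical measure converges to $\mu^t$ in probability \cite[Thm.~2.6.1]{AGZ}.
\end{itemize}
By continuity in $t_k$, we can choose $N_k>\max(N_{k-1},k^2)$ and $t_k$ with the following property. At size $N_k$, the interval $J_k'$ contains an eigenvalue with probability $1/2$, and $I_k\setminus J_k'$ does so with probability at most $1/10$. We then decrease the numbers $\epsilon_j$, $j>k$, so that all later choices together change the law at size $N_k$ by at most $1/10$ in total variation. This is possible because each $t_j$ changes the potential by $|t_j|$ times a bounded function.

Let $V$ be the potential obtained in the limit. Each of the events $\{\Xi_{N_k}h_k=0\}$ and $\{\Xi_{N_k}h_k\ge1\}$ has probability at least $3/10$. So $\Xi_{N_k}h_k-\E[\Xi_{N_k}h_k]$ does not tend to $0$ in probability.

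Put $\eta_N=1/k$ for $N_k\le N<N_{k+1}$. This is a mesoscopic scale. The functions $f_k=h_k(\cdot/k)$ satisfy $\Xi_{N_k}^{0,\eta}f_k=\Xi_{N_k}h_k$, and they tend to $0$ in the Banach space with norm $\|f\|_{L^1}+\sigma(f)$. Realize all the ensembles on one probability space. The linear maps
\[
f\mapsto\Xi_N^{0,\eta}f-\E\big[\Xi_N^{0,\eta}f\big]
\]
are continuous from this Banach space to the space of random variables with convergence in probability. We have just shown that they are not equicontinuous. By the Banach--Steinhaus theorem, there is an $f$ whose images form an unbounded set, that is, a sequence which is not tight.\qed

\begin{thebibliography}{99}

\bibitem{AGZ} G.~Anderson, A.~Guionnet and O.~Zeitouni, \emph{An Introduction to Random Matrices}, Cambridge University Press, 2010.

\bibitem{BL} F.~Bekerman and A.~Lodhia, \emph{Mesoscopic central limit theorem for general $\beta$-ensembles}, Ann. Inst. Henri Poincar\'e Probab. Stat. 54 (2018); arXiv:1605.05206.

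\bibitem{BE} M.~Berg\`ere and B.~Eynard, \emph{Determinantal formulae and loop equations}, arXiv:0901.3273.

\bibitem{BOS} A.~Borodin, G.~Olshanski and E.~Strahov, \emph{Giambelli compatible point processes}, Adv. in Appl. Math. 37 (2006).

\bibitem{BMP} P.~Bourgade, K.~Mody and M.~Pain, \emph{Optimal local law and central limit theorem for $\beta$-ensembles}, Comm. Math. Phys. 390 (2022); arXiv:2103.06841.

\bibitem{BP} S.~Breimesser and D.~Pearson, \emph{Asymptotic value distribution for solutions of the Schr\"odinger equation}, Math. Phys. Anal. Geom. 3 (2000).

\bibitem{BD} J.~Breuer and M.~Duits, \emph{Universality of mesoscopic fluctuations for orthogonal polynomial ensembles}, Comm. Math. Phys. 342 (2016); arXiv:1411.5205.

\bibitem{BO} J.~Breuer and D.~Ofner, \emph{Mesoscopic universality for circular orthogonal polynomial ensembles}, arXiv:2409.09803.

\bibitem{DKM} P.~Deift, T.~Kriecherbauer and K.~McLaughlin, \emph{New results on the equilibrium measure for logarithmic potentials in the presence of an external field}, J. Approx. Theory 95 (1998).

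\bibitem{DKMVZ} P.~Deift, T.~Kriecherbauer, K.~McLaughlin, S.~Venakides and X.~Zhou, \emph{Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory}, Comm. Pure Appl. Math. 52 (1999).

\bibitem{DLP} C.~Dworaczek Guera, G.~Lambert and L.~Peilen, \emph{Mesoscopic transition for $\beta$-ensembles at intermediary temperature}, arXiv:2609.25301.

\bibitem{ELS} B.~Eichinger, M.~Luki\'c and B.~Simanek, \emph{An approach to universality using Weyl $m$-functions}, arXiv:2108.01629.

\bibitem{Kop} P.~Kopel, \emph{Regularity conditions for convergence of linear statistics of GUE}, arXiv:1510.02988.

\bibitem{Lam} G.~Lambert, \emph{Mesoscopic fluctuations for unitary invariant ensembles}, arXiv:1510.03641.

\bibitem{LS} B.~Landon and P.~Sosoe, \emph{Almost-optimal bulk regularity conditions in the CLT for Wigner matrices}, arXiv:2204.03419.

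\bibitem{LL} E.~Levin and D.~Lubinsky, \emph{Universality limits in the bulk for varying measures}, Adv. Math. 219 (2008).

\bibitem{Liu} W.~Liu, \emph{Mesoscopic edge universality of orthogonal polynomial ensembles}, arXiv:2501.14422.

\bibitem{MNT} A.~M\'at\'e, P.~Nevai and V.~Totik, \emph{Szeg\H o's extremum problem on the unit circle}, Ann. of Math. 134 (1991).

\bibitem{Ofn} D.~Ofner, \emph{Stability of mesoscopic fluctuations of orthogonal polynomial ensembles under sparse decaying perturbations}, arXiv:2410.07699.

\bibitem{Pei} L.~Peilen, \emph{Local laws and a mesoscopic CLT for $\beta$-ensembles}, Comm. Pure Appl. Math. 77 (2024); arXiv:2208.14940.

\bibitem{Rem} C.~Remling, \emph{The absolutely continuous spectrum of Jacobi matrices}, Ann. of Math. 174 (2011).

\bibitem{ST} E.~Saff and V.~Totik, \emph{Logarithmic Potentials with External Fields}, Springer, 1997.

\bibitem{Sos} A.~Soshnikov, \emph{The central limit theorem for local linear statistics in classical compact groups and related combinatorial identities}, Ann. Probab. 28 (2000).

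\bibitem{SW} P.~Sosoe and P.~Wong, \emph{Regularity conditions in the CLT for linear eigenvalue statistics of Wigner matrices}, Adv. Math. 249 (2013); arXiv:1210.5666.

\bibitem{Ste} E.~Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem{SF} E.~Strahov and Y.~Fyodorov, \emph{Universal results for correlations of characteristic polynomials: Riemann--Hilbert approach}, Comm. Math. Phys. 241 (2003).

\bibitem{Tot} V.~Totik, \emph{Weighted Approximation with Varying Weight}, Lecture Notes in Math. 1569, Springer, 1994.

\bibitem{Zha} A.~Zhang, \emph{Almost-optimal CLT for G$\beta$E via Lorentzian polynomials}, arXiv:2610.24211.

\end{thebibliography}

\end{document}
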